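\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\WW}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\lf}{\mathfrak l}
\newcommand{\X}{\mathfrak X}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lt}{\operatorname{lt}}
\newcommand{\dep}{\operatorname{dp}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[W-algebras associated to $G(m,1,n)$]{On W-algebras associated to the reflection groups $G(m,1,n)$ and their $C_2$-algebras}
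\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $m\geq 3$ and $n\geq 1$ we construct the $N=2$ vertex operator superalgebra $\WW_{m,n}$ which Bonetti, Meneghelli and Rastelli conjecturally attached to the complex reflection group $G(m,1,n)$. It is the joint kernel of $n$ fermionic screening operators on a $\beta\gamma bc$-system of rank $n$. We prove that it is simple and strongly finitely generated, and that its associated variety is $T^*\C^n/G(m,1,n)$. For $m=3,4$ these are the vertex algebras expected from two infinite series of four-dimensional $N=3$ theories. The antichiral generators are produced by a second screening operator, which belongs to $\widehat{\mathfrak{sl}}_{n+1}$ at level $-n-1+1/m$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Vertex operator superalgebras of negative central charge have become a standard tool in four-dimensional superconformal field theory. Every $N=2$ theory gives rise to one \cite{B+}, and its associated variety is expected to be the Higgs branch \cite{BR}. If the theory has a Lagrangian, the vertex algebra is a BRST reduction of free fields. The $N=3$ S-fold theories of \cite{GR}, \cite{AT} have no such description, and already the existence of their vertex algebras is a problem.

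A precise proposal was made by Bonetti, Meneghelli and Rastelli in \cite{BMR}. Let $\Gamma\subset GL(\h)$ be a complex reflection group with degrees $d_1,\dots,d_n$. They conjectured that the $\beta\gamma bc$-system of rank $n$ contains an extension $\WW_\Gamma$ of the $N=2$ superconformal algebra of central charge
$$c=-3\sum_{i=1}^n(2d_i-1)$$
with the following properties: (i) it is simple and strongly finitely generated; (ii) it has one chiral and one antichiral generator of conformal weight $d_i/2$ for each $i$; (iii) setting derivatives and fermions to zero identifies its reduced $C_2$-algebra with $\C[\h\oplus\h^*]^\Gamma$.

Generators are written down in \cite{BMR} for the cyclic groups (cf. \cite{A}, \cite{NT}), the Coxeter groups of rank at most three, and $G(3,1,2)$. For Weyl groups the BRST construction supplies a candidate. For symmetric groups, Arakawa, Kuwabara and M\"oller \cite{AKM} constructed an algebra with the predicted associated variety and free field realization; see \cite{H} for strong generators in type $A$, and \cite{CSYZ} for chiralizations of other quiver varieties.

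The S-fold theories with discrete flux correspond to the groups $G(m,1,n)=\Z_m\wr S_n$ with $m=3,4$. For $m\geq3$ and $n\geq2$ we know of no construction in the literature beyond $G(3,1,2)$, and of no proof of (i) or (iii) even in that case. The algebra in question is not the $\Gamma$-orbifold of a free field algebra on $\h\oplus\h^*$, as its central charge shows, so the recent results on orbifolds in \cite{R} do not apply.

In this paper we prove (i)--(iii) for all these groups. We define $\WW_{m,n}=\WW_{G(m,1,n)}$ as the joint kernel of $n$ odd screening operators (cf. Section \ref{screenings}). Our first result is

\begin{theorem}\label{main1}
Let $m\geq3$ and $n\geq1$. Then $\WW_{m,n}$ is a simple, strongly finitely generated $N=2$ vertex operator superalgebra of CFT type and central charge $-3n(mn+m-1)$. Its chiral and antichiral rings are polynomial rings with generators of conformal weights $m/2,m,\dots,nm/2$. Together with the two supercurrents, these rings generate $\WW_{m,n}$.
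\end{theorem}

Next we determine the associated variety. Write $R_V=V/C_2(V)$.

\begin{theorem}\label{main2}
Setting derivatives and fermions to zero induces an isomorphism of Poisson algebras
$$(R_{\WW_{m,n}})_{\rm red}\cong\C[\h\oplus\h^*]^{G(m,1,n)}.$$
In particular, $\WW_{m,n}$ is quasi-lisse.
\end{theorem}

Along the way we identify the image of Zhu's algebra in its action on the chiral ring. Let $\delta$ be the Jacobian of the basic invariants, and $D(\h)$ the algebra of polynomial differential operators.

\begin{theorem}\label{main3}
For $\Gamma=G(m,1,n)$, the zero modes of $\WW_{m,n}$ act on the chiral ring $\C[\h]^\Gamma$ as the algebra $\delta^{-1}D(\h)^\Gamma\delta$.
\end{theorem}

Our use of a second screening operator follows a pattern that Adamovi\'c and Milas \cite{AM} used for an unrelated problem, the $C_2$-cofiniteness of extensions of the $(2,p)$ minimal models. They work inside the kernel of the zero mode of an odd field which anticommutes with itself. Generators that cannot be seen directly are obtained by applying an additional screening operator to an extremal vector. The action of the new generator on top components is a residue which factors into binomial coefficients, and this is what gives control of the $C_2$-algebra.

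Each of these steps has a counterpart here. The hidden generator is the antichiral one, and the residue is computed in Theorem \ref{residue}. Our additional operator cannot be the quadratic derivation of \cite{AM}, which does not commute with $\Gamma$ when $m\geq3$. We use a parabolic Wakimoto screening operator instead, and carry the resulting vector to the $\beta\gamma bc$-system by a Hamiltonian reduction. For $m=1$ this reduction is essentially the one in \cite{AKM}. For $n=1$ the screening operator is the one behind the algebras $\mathcal V^{(p)}$ of \cite{A}, \cite{ACGY}. Since we have no explicit list of strong generators, the passage to the $C_2$-algebra needs two further arguments, given in Section \ref{c2} and in the appendix.

Several questions remain. We do not determine a minimal set of strong generators or its supermultiplet structure, on which \cite{BMR} also makes predictions, and we do not compute the character. It would also be interesting to classify the irreducible $\WW_{m,n}$-modules.

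\section{Fermionic screening operators and the algebras $\WW_\Gamma$}\label{screenings}

We write $Y(a,z)=\sum a_{(j)}z^{-j-1}$, and $\partial$ is the translation operator.

Let $U$ be a smooth affine variety with \'etale coordinates $x_1,\dots,x_n$. The chiral de Rham complex $\Omega(U)$ is the vertex superalgebra generated by $\OO(U)$, even fields $p_i$ and odd fields $\phi_i,\psi_i$, with
$$p_i(z)f(w)\sim\frac{(\partial f/\partial x_i)(w)}{z-w},\qquad \phi_i(z)\psi_j(w)\sim\frac{\delta_{ij}}{z-w}.$$
Wick ordering identifies it with the free supercommutative $\OO(U)$-algebra in the \emph{variables} $\partial^{j+1}x_i,\partial^jp_i,\partial^j\phi_i,\partial^j\psi_i$, $j\geq0$. We use the following facts from \cite{MSV}. The algebra $\Omega(U)$ does not depend on the coordinates, and dominant \'etale maps induce embeddings. The fields $\phi_i$ and $\psi_i$ transform like $dx_i$ and $\partial/\partial x_i$. On passing to coordinates with Jacobian $\delta$, the vector $\sum p_i\phi_i$ changes by $-\partial(\sum\phi_i\,\partial_{x_i}\log\delta)$.

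Two gradings are independent of the coordinates. The \emph{fermion number} is $1$ on $\phi_i$ and $-1$ on $\psi_i$. The \emph{level} is given by
$$|f|=|\psi_i|=0,\qquad |p_i|=|\phi_i|=1,\qquad |a_{(j)}b|=|a|+|b|-j-1.$$
If a graded subalgebra $V$ contains a function $f\neq0$, then the subalgebra generated by $V$ and $f^{-1}$ is
\begin{equation}\label{ore}
V[f^{-1}]=\bigcup_{l\geq0}f_{(-1)}^{-l}V.
\end{equation}
Indeed, $\operatorname{ad}f_{(-1)}$ is nilpotent on every mode, and $f(z)^{-1}$ can be expanded as a geometric series around $f_{(-1)}^{-1}$.

Now let $\Gamma\subset GL(\h)$ be any finite group generated by complex reflections. Choose orthonormal coordinates $x_i$ for an invariant Hermitian form, and basic invariants $y_i$ of degrees $d_i$. Put $Y=\h/\Gamma$ and $\delta=\det(\partial y_i/\partial x_j)$. Up to a scalar $\delta=\prod_H\alpha_H^{m_H-1}$, where $H=\ker\alpha_H$ runs over the reflecting hyperplanes and $m_H$ is the order of the pointwise stabilizer of $H$. Let $\h^\circ=\{\delta\neq0\}$. Then
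$$M:=\Omega(Y)\subset\Omega(\h^\circ),$$
and $M$ is the $\beta\gamma bc$-system of rank $n$. We denote its generators by $y_i,q_i,\theta_i,\eta_i$, and keep $x_i,p_i,\phi_i,\psi_i$ for $\h^\circ$. Put $\chi_i=\partial\psi_i$.

The odd fields $\phi_i$ anticommute with each other. Define the screening operators $Q_i=\phi_{i(0)}=\partial/\partial\psi_i$ and the vertex superalgebras
$$\F=\bigcap_i{\rm Ker}_{\Omega(\h^\circ)}Q_i,\qquad \WW_\Gamma=M\cap\F .$$
Thus $\F$ consists of the polynomials that involve no undifferentiated $\psi_i$. In rank one this screening operator appears in \cite{A} and \cite{BMR}. The algebra $\WW_\Gamma$ is unchanged if we shrink $\h^\circ$, and $\WW_{\Gamma\times\Gamma'}=\WW_\Gamma\otimes\WW_{\Gamma'}$.

The standard $N=2$ structure of $M$ (cf. \cite{W}, \cite{BMR}) has central charge $c=-3\sum(2d_i-1)$ and is given by
\begin{align*}
G^-&=\sum q_i\theta_i, & G^+&=\sum\bigl(d_i\,\partial(y_i\eta_i)-\partial y_i\,\eta_i\bigr),\\
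J&=\sum\bigl(d_iy_iq_i+(d_i-1)\theta_i\eta_i\bigr), & \omega&=\sum(q_i\partial y_i-\theta_i\partial\eta_i)-\tfrac12\partial J.
\end{align*}
We have $G^-_{(2)}G^+=-c/3$, $G^-_{(1)}G^+=J$ and $G^-_{(0)}G^+=\frac12\partial J-\omega$. The transformation rules give
$$G^-=\sum p_i\phi_i-\partial\Bigl(\sum\phi_i\,\partial_{x_i}\log\delta\Bigr),\qquad G^+=\sum x_i\chi_i,$$
so all four vectors lie in $\WW_\Gamma$. The \emph{charge} $J_{(0)}$ is $1$ on $x_i$, $-1$ on $p_i$ and $0$ on $\phi_i,\psi_i$. We call $|v|^*=|v|+({\rm charge\ of\ }v)$ the \emph{colevel}. The conformal weight is $\frac12(|v|+|v|^*)$. The chiral and antichiral rings are the subspaces of level zero and of colevel zero. Clearly the chiral ring is $\C[Y]$.

We grade the vector space $\Omega(\h^\circ)$ by \emph{depth}: functions and $p_i$ have depth $0$, $\dep\phi_i=\frac12$, $\dep\psi_i=-\frac12$, and $\partial$ adds $1$. Let $\lt(v)$ be the nonzero component of $v$ of lowest depth. By Wick's theorem, the part of $a_{(j)}b$ with $t$ contractions is a differential operator of order at most $t$ in $b$, and has depth
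\begin{equation}\label{wick}
\dep a+\dep b+t-j-1.
\end{equation}
For $j\geq0$ only $t\geq1$ occurs. In that case let $\xi_{a,j}$ be the part of $\lt(a)_{(j)}$ with one contraction. It is a derivation of the supercommutative product, and $\xi_{a,j}\lt(v)$ is either zero or equal to $\lt(a_{(j)}v)$.

For $v\in\F$ let $\sigma(v)\in\OO(T^*\h^\circ)$ be the component of depth zero. This \emph{symbol} is the class of $v$ in $R_{\Omega(\h^\circ)}$ modulo odd elements. Hence it can be computed in any coordinates by setting derivatives and fermions to zero, and it induces a Poisson homomorphism $R_{\WW_\Gamma}\to\OO(T^*\h^\circ)^\Gamma$. The \emph{zero mode} $o(v)=v_{(|v|-1)}$ acts on $\OO(\h^\circ)$ as a differential operator of order at most $|v|$, whose symbol in that order is $\sigma(v)$.

\begin{lemma}\label{circ}
The algebra $\sigma(\WW_\Gamma)$ is closed under the product $f\circ g=\sum_i\partial_{x_i}f\,\partial_{p_i}g$.
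\end{lemma}

\begin{proof}
Let $a,b\in\WW_\Gamma$. Up to terms of higher depth, $G^-_{(0)}a=\sum\partial_{x_i}\sigma(a)\,\phi_i$ and $G^+_{(0)}b=-\sum\partial_{p_i}\sigma(b)\,\chi_i$. By (\ref{wick}), the symbol of $(G^-_{(0)}a)_{(1)}G^+_{(0)}b$ is $-\sigma(a)\circ\sigma(b)$.
\end{proof}

A \emph{frame} is a collection of $4n$ vectors of $\F$ of the form
$$y_i,\qquad\sum_lA_{il}\phi_l,\qquad\sum_lA'_{il}\chi_l,\qquad\sum_l(A''_{il}p_l+B_{il}\,\partial x_l),$$
where the matrices have entries in $\OO(\h^\circ)$ and $A,A',A''$ have nonzero determinants. We may shrink $\h^\circ$ so that they are invertible.

\begin{lemma}\label{frame}
Let $a$ run over a frame.
\begin{itemize}
\item[(i)] Let $j_0\geq1$, and let $w$ be a variable of depth at least $j_0-\frac12$. Then $\partial/\partial w$ is a locally finite combination of the $\xi_{a,j}$, $j\geq j_0$, with coefficients in $\F$.
\item[(ii)] A vector of $\Omega(\h^\circ)$ annihilated by all modes $a_{(j)}$ that lower the level has level zero.
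\end{itemize}
\end{lemma}

\begin{proof}
The derivation $\xi_{a,j}$ has coefficients in $\F$, and these have nonnegative depth. So it only differentiates variables of depth at least $j-\dep\lt(a)$. For the four families, the terms where equality holds are $\pm j!$ times
$$\sum_l\frac{\partial y_i}{\partial x_l}\frac{\partial}{\partial(\partial^jp_l)},\quad
\sum_lA_{il}\frac{\partial}{\partial(\partial^j\psi_l)},\quad
\sum_lA'_{il}\frac{\partial}{\partial(\partial^{j-1}\phi_l)},\quad
\sum_lA''_{il}\frac{\partial}{\partial(\partial^jx_l)}+\cdots,$$
where the dots stand for a combination of the $\partial/\partial(\partial^jp_l)$. The system is block triangular with invertible diagonal blocks, which gives (i).

The modes in (ii) are the $a_{(j)}$ with $j\geq1$ and the $y_{i(0)}$. Let $v$ be homogeneous for the level and annihilated by them. By (i), $\lt(v)$ depends only on $x,p,\psi$. The derivations $\xi_{y_i,0}$ exclude $p$. So $|v|=0$.
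\end{proof}

\section{Parabolic Wakimoto modules and a second screening operator}\label{wakimoto}

Fix $m,n\geq1$ and put $\nu=1/m$, $k=\nu-n-1$. The indices $i,j,l$ run from $1$ to $n$. Let $\g=\mathfrak{sl}_{n+1}$, with the last row and column labelled by $0$, and let $e_{ij},e_{i0},e_{0j},e_{00}$ be the traceless parts of the matrix units. The $e_{ij}$ span a Levi subalgebra $\lf\cong\mathfrak{gl}_n$. Its Killing form is denoted by $\kappa$, and $\tr$ is the trace form of $\g$.

We recall chiral differential operators on a reductive group (cf. \cite{AG}, \cite{GMS}). For each invariant form $\kappa_1$ on $\lf$ there is a universal vertex algebra generated by $\OO(GL_n)$ and by currents of level $\kappa_1$ acting on functions as invariant vector fields. It is simple, and its $C_2$-algebra is $\OO(T^*GL_n)$. The commutant of the currents is the universal affine vertex algebra of level $-\kappa_1-\kappa$, which acts by the opposite invariant vector fields.

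Let $\mathcal D$ be this algebra for the Levi subgroup $\{{\rm diag}(X,\det X^{-1})\}$, with currents $I$ of level $\nu\tr-\frac12\kappa$ and commuting currents $I'$ of level $-\nu\tr-\frac12\kappa$. We set $K_{ij}=I_{ij}-\delta_{ij}I_{00}$, and similarly for $I'$. On functions,
$$K_{ij(0)}=\sum_lX_{il}\frac{\partial}{\partial X_{jl}},\qquad K'_{ij(0)}=-\sum_lX_{lj}\frac{\partial}{\partial X_{li}}.$$
Let $\mathcal B$ be the tensor product of $\mathcal D$ with a $\beta\gamma$-system of rank $n$, where $\beta_{i(0)}\gamma_j=\delta_{ij}$. We view $\beta$ as a column and $\gamma$ as a row. We grade $\mathcal B$ by $|X|=|\gamma|=0$ and $|I|=|\beta|=1$. The parabolic Wakimoto realization (\cite{FF}, \cite[Section 6.3]{F}) says that the Wick ordered fields
\begin{gather*}
E_{i0}=\beta_i,\qquad E_{ij}=I_{ij}-\gamma_j\beta_i,\\
E_{0j}=\sum_i\gamma_iK_{ij}-\gamma_j\sum_i\gamma_i\beta_i+k\,\partial\gamma_j
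\end{gather*}
generate an action of $\widehat\g$ at level $k$. They commute with $I'$.

Put $\vv=\gamma X$. On functions, $\g$ acts by left multiplication of the $(n+1)\times n$ matrix $\binom X\vv$. Let $\mathcal A\subset\mathcal B$ be the subalgebra of vectors on which $\g$ acts locally finitely. Since the divisor $\det X=0$ is not $\g$-invariant,
\begin{equation}\label{functions}
\text{the functions contained in }\mathcal A\text{ are }\C[X,\vv].
\end{equation}
In $R_{\mathcal B}$, let $P_{ij}$ and $\ww_i$ be the momenta conjugate to $X_{ji}$ and $\vv_i$. Then, in $R_{\mathcal B}$,
\begin{equation}\label{momenta}
\beta=X\ww,\qquad K=X(PX+\ww\vv)X^{-1}.
\end{equation}

\begin{proposition}\label{Xbar}
There are vectors $\bar X_{ij},\bar X_{i0}\in\mathcal A$ with $|\bar X|=m$ which are annihilated by the positive modes of $E$ and $I'$, and transform like $P_{ij},\ww_i$ under their zero modes. Their classes in $R_{\mathcal B}$ are the entries of
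$$\frac{(-m)^{m-1}}{(m-1)!}\,(PX+\ww\vv)^{m-1}(P,\ww).$$
\end{proposition}

\begin{proof}
For a finite-dimensional $\lf$-module $F$, let $W(F)$ be the tensor product of the $\beta\gamma$-system with the module for the currents $I$ induced from $F$. Let $\Phi$ be the $\lf$-module with basis $\Phi_l=e_{0l}$, so that $K_{ij(0)}\Phi_l=-\delta_{il}\Phi_j-\delta_{ij}\Phi_l$. The Sugawara formula gives
\begin{equation}\label{KZ}
L(-1)\Phi_j=-m\sum_iK_{ij(-1)}\Phi_i .
\end{equation}
The vector $s=\sum_l\beta_{l(-1)}\Phi_l\in W(\Phi)$ is annihilated by the nonnegative modes of $E_{i0}$ and $E_{ij}$. For $E_{0j}$, the terms cubic in $\beta,\gamma,\Phi$ cancel, and we get
\begin{equation}\label{scr}
\begin{split}
E_{0j(0)}s&=-\sum_iK_{ij(-1)}\Phi_i=\nu L(-1)\Phi_j,\\
E_{0j(1)}s&=(k+n+1)\Phi_j=\nu\Phi_j .
\end{split}
\end{equation}

Let $\C e$ be the one-dimensional $\lf$-module with $K_{ij(0)}e=\delta_{ij}e$. Since it is trivial for $\mathfrak{sl}_n$, there is an intertwining operator $\mathcal Y$ of type $\binom{W(\Phi\otimes\C e)}{W(\Phi)\ W(\C e)}$. It is the product of the $\beta\gamma$ vertex operator, the module map for $\widehat{\mathfrak{sl}}_n$ transposed by skew-symmetry, and the Fock intertwining operator for the center of $\lf$. The two central weights have scalar product $-1/\nu=-m$. Therefore
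$$\mathcal Y(s,z)e=z^{-m}e^{zL(-1)}s,$$
where we identify $W(\Phi)$ with $W(\Phi\otimes\C e)$ by the linear map commuting with creation operators. \emph{Since $m$ is an integer}, the residue $S=\Res_z\mathcal Y(s,z)$ is defined. By (\ref{scr}),
$$[E_{0j(t)},\mathcal Y(s,z)]=\nu\,\partial_z\bigl(z^t\,\mathcal Y(\Phi_j,z)\bigr),$$
so $S$ commutes with $\widehat\g$.

We have $E_{0j(0)}e=\gamma_je$ and $E_{0i(0)}\gamma_je=0$. So the vectors $e$ and $-\gamma_je$ span a copy of the dual vector representation of $\g$, annihilated by positive modes. For each $i$ there is a module homomorphism $\iota_i:W(\Phi\otimes\C e)\to\mathcal B$ with $\Phi_l\otimes e\mapsto(X^{-1})_{il}$. Put
\begin{equation}\label{defX}
\bar X_{i0}=\iota_iSe,\qquad\bar X_{ij}=-E_{0j(0)}\bar X_{i0}.
\end{equation}
The statements about $E$ follow. Those about $I'$ hold because these vectors are obtained from the entries $(X^{-1})_{il}$ by operators commuting with $I'$.

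By (\ref{KZ}), the class of $\bar X_{i0}$ is $\frac{(-m)^{m-1}}{(m-1)!}(X^{-1}K^{m-1}\beta)_i$. In view of (\ref{momenta}), this is the last column of the stated matrix. The other columns follow by $\g$-equivariance.
\end{proof}

\section{The vertex operator superalgebra $\WW_{m,n}$}\label{generators}

In this section $\Gamma=G(m,1,n)$. We allow all $m\geq1$, because the symmetric groups will be needed in an induction. If $m=1$, we remove the coordinate hyperplanes from $\h^\circ$.

Let $\Lambda$ be a system of $n$ pairs of fermions with $\bb_{i(0)}\cc_j=\delta_{ij}$, where $\bb$ is a column and $\cc$ a row. We give $\bb_i$ and $\cc_i$ the levels and fermion numbers of $\phi_i$ and $\psi_i$. In $\mathcal C=\mathcal B\otimes\Lambda$ consider the currents
$$\mu_{ij}=E_{ij}+I'_{ij}+\bb_i\cc_j .$$
The contributions of $\beta\gamma$ and $\bb\cc$ to the central term cancel, so these currents have level $-\kappa$. They act on $X$ by conjugation. A superscript $\mu$ will denote their commutant.

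Define functions $y_j$, and a matrix $g$ with rows $g_j$, by
$$\det(\zeta-X)=\zeta^n-\sum_jy_j\zeta^{n-j},\qquad\vv\operatorname{adj}(\zeta-X)=\sum_jg_j\zeta^{n-j}.$$
We take the values of the $y_j$ at $X={\rm diag}(x_1^m,\dots,x_n^m)$ as the basic invariants of $\Gamma$. We have $g_1=\vv$ and $g_jX=g_{j+1}+y_j\vv$, with $g_{n+1}=0$. Thus $gXg^{-1}$ is a companion matrix, and $(g,y)$ is an isomorphism
\begin{equation}\label{slice}
\{(X,\vv):\det g\neq0\}\cong GL_n\times Y,
\end{equation}
where $X$ is allowed to be singular.

On functions $E_{0i(0)}=\sum_l\vv_l\,\partial/\partial X_{il}$, which adds $\vv$ to the $i$-th row of $X$. Hence $E_{0i(0)}y_j=g_{ji}$. Also $E_{0i(0)}g=0$, because the entries of $\vv\operatorname{adj}(\zeta-X)$ are, up to sign, the maximal minors of $\binom{\zeta-X}{\vv}$ containing the last row. The $E_{0i}$ commute with each other. It follows that
$$y_j,\qquad q_j=\sum_iE_{0i(-1)}(g^{-1})_{ij},\qquad\theta_j=(g\bb)_j,\qquad\eta_j=(\cc g^{-1})_j$$
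satisfy the relations of $M$ and commute with $g$ and $\mu$.

Let $\mathcal D'$ be the algebra of chiral differential operators on $GL_n$ of level $-\kappa$. Sending its generators to $g$ and $\mu$, we obtain a homomorphism
$$\mathcal D'\otimes M[y_n^{-1}]\longrightarrow\mathcal C[\det g^{-1}].$$
It is injective since the source is simple. By (\ref{slice}) its image contains all functions, the fermions, and lifts of a basis of vector fields, so it is an isomorphism. The commutant of $\mu$ in $\mathcal D'$ is the universal affine vertex algebra of level zero, which has the quotient $\C$. We get a homomorphism
$$\Theta:\mathcal C[\det g^{-1}]^\mu\longrightarrow M[y_n^{-1}]\subset\Omega(\h^\circ).$$
It is the identity on $M[y_n^{-1}]$, and it preserves level and fermion number. In the $C_2$-algebra, $\Theta(v)$ is congruent to $v$ modulo the ideal generated by the $\mu_{ij}$. In particular, the symbol of $\Theta(v)$ is obtained from the class of $v$ by the substitution
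\begin{equation}\label{subst}
\begin{gathered}
X={\rm diag}(x_i^m),\qquad P={\rm diag}\bigl(\nu\,x_i^{1-m}p_i\bigr),\\
\vv=(1,\dots,1),\qquad\ww=\bb=\cc=0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{regular}
We have $\Theta((\mathcal A\otimes\Lambda)^\mu)\subset M$.
\end{lemma}

\begin{proof}
Let $\mathcal C'=(\mathcal A\otimes\Lambda)[\det g^{-1}]$ and $M'=\Theta(\mathcal C'^\mu)$. Then $M\subset M'$. So $M'$ is stable under multiplication by, and differentiation in, each variable of $M$, and it contains the coefficients of its elements. Formula (\ref{ore}) holds in $\mathcal C$ with the same proof. Together with (\ref{functions}), it shows that the functions in $\mathcal C'$ are $\C[X,\vv][\det g^{-1}]$. By (\ref{slice}) the invariant ones are $\C[Y]$. Hence $M'=M$.
\end{proof}

The next result relates the two kinds of screening operators.

\begin{proposition}\label{kernel}
We have $\Theta(\mathcal C^\mu)\subset\F$.
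\end{proposition}

\begin{proof}
Put $V=\Theta(\mathcal C^\mu)$. Vectors of level zero in $\mathcal C$ depend only on $X,\gamma,\cc$. The operator $\sum\mu_{ii(0)}$ is zero on $X$ and $-1$ on both $\gamma$ and $\cc$. So the vectors of level zero in $V$ are functions.

It is enough to find a frame in $V\cap\F$. Indeed, let $v\in V$ have positive level, and assume that all vectors of $V$ of smaller level lie in $\F$. The modes of the frame supercommute with $Q_i$, so those which lower the level annihilate $Q_iv$. Since $|Q_iv|=|v|$, Lemma \ref{frame} gives $Q_iv=0$.

For $u\geq1$ and $t\geq0$ consider
$$\vartheta_u=\gamma X^u\bb,\qquad\rho_t=\cc X^t\beta,\qquad\pi_t=\sum_{j,l}\bigl(K_{jl}-\nu\,\bb_j\cc_l\bigr)_{(-1)}(X^t)_{lj}.$$
The first two are clearly in $\mathcal C^\mu$. For $\pi_t$ only the modes $\mu_{ij(1)}$ have to be checked. With $F=X^t$, the terms containing $K$ give
$$\sum_lK_{il(0)}F_{lj}-\sum_lK_{lj(0)}F_{il}+(\nu-n)F_{ij}+\delta_{ij}\tr F.$$
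The two sums equal $\sum_{r=0}^{t-1}\tr(X^r)(X^{t-r})_{ij}$ and $\sum_{r=1}^{t}\tr(X^r)(X^{t-r})_{ij}$, so the total is $\nu F_{ij}$. The fermions contribute $-\nu F_{ij}$. Thus $\pi_t\in\mathcal C^\mu$.

Since $u\vartheta_u=\sum_i(E_{0i(0)}\tr X^u)\bb_i=\sum_j(\partial\tr X^u/\partial y_j)\theta_j$, we have
$$\Theta\vartheta_u=m\sum_ix_i^{mu-1}\phi_i\in\F .$$

The derivation $\pi_{t(0)}$ sends $X\mapsto X^{t+1}$, $\gamma\mapsto0$ and $\bb\mapsto-\nu X^t\bb$. Hence
$$\pi_{t(0)}\vartheta_u=(u-\nu)\vartheta_{u+t}.$$
On $\OO(\h^\circ)$ the operator $(\Theta\pi_t)_{(0)}$ is the vector field $\nu\sum x_i^{mt+1}\partial_{x_i}$, which sends $x_i^{mu-1}$ to $(u-\nu)x_i^{m(u+t)-1}$. Comparing, we find that $\sum_ix_i^{mu-1}(\Theta\pi_t)_{(0)}\phi_i=0$ for all $u$. So $(\Theta\pi_t)_{(0)}\phi_i=0$. The higher products vanish for reasons of level and fermion number. By skew-symmetry $\Theta\pi_t\in\F$, and its symbol is $\nu\sum x_i^{mt+1}p_i$.

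Finally, with $F=X^{u+t}$, Wick's theorem gives $\vartheta_{u(1)}\rho_t=-\tr F$ and
$$\vartheta_{u(0)}\rho_t\equiv\gamma F\beta-\sum_{j,l}\bb_j\cc_lF_{lj}\equiv-\sum_{j,l}\mu_{jl}F_{lj}\pmod{C_2(\mathcal C)},$$
where we used $[F,X]=0$. So $\Theta(\vartheta_{u(0)}\rho_t)$ lies in $C_2(M[y_n^{-1}])$. Having level one and fermion number zero, it is of the form $\sum f_j\,\partial y_j$, and hence lies in $\F$. By the gradings we can write
$$Q_i\Theta\rho_t=\sum a_jp_j+\sum a_{jl}\phi_j\psi_l+\sum a'_j\,\partial x_j .$$
This vector is annihilated by all $(\Theta\vartheta_u)_{(0)}$, by what we just proved. It is also annihilated by all $y_{j(0)}$ and $(\Theta\pi_u)_{(1)}$, since these send $\Theta\rho_t$ to level zero. Applying the $y_{j(0)}$, the $(\Theta\vartheta_u)_{(0)}$ and the $(\Theta\pi_u)_{(1)}$ in this order, we get $a_j=0$, $a_{jl}=0$ and $a'_j=0$. So $\Theta\rho_t\in\F$, and the value of $\vartheta_{u(1)}\rho_t$ shows that $\Theta\rho_t=-\nu\sum x_i^{mt+1}\chi_i$.

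Taking $n$ consecutive values of $u$ and of $t$, we obtain a frame.
\end{proof}

\begin{remark}{\em
The commutant of the currents $E_{ij}+\bb_i\cc_j$ in $V^k(\g)\otimes\Lambda$ is the Kazama--Suzuki algebra of $\mathbb P^n$ \cite{KS}, and $\Theta$ maps it to $\WW_{m,n}$. The operator $\sum Q_i$ is the zero mode of $d\tr X^{k+n+1}$. For positive integral $k$, the function $\tr X^{k+n+1}$ is the Landau--Ginzburg potential proposed for this coset in \cite{LVW}. This coincidence suggested our construction.}
\end{remark}

\begin{theorem}\label{onto}
For $\Gamma=G(m,1,n)$ we have $\sigma(\WW_\Gamma)\supset\C[x,p]^\Gamma$.
\end{theorem}

\begin{proof}
The invariants are generated by the power sums $s_{a,b}=\sum_ix_i^ap_i^b$ with $a\equiv b\pmod m$. The $s_{jm,0}$ lie in the chiral ring, and $s_{1,1}=\sigma(J)$.

By Lemma \ref{regular} and Proposition \ref{kernel}, $\Theta$ maps $(\mathcal A\otimes\Lambda)^\mu$ to $\WW_\Gamma$. By Proposition \ref{Xbar} this applies to $\sum\bar X_{ii}$, and (\ref{subst}) gives
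\begin{equation}\label{ybar}
\bar y:=(-1)^{m-1}m!\;\Theta\Bigl(\sum_i\bar X_{ii}\Bigr)\in\WW_\Gamma,\qquad\sigma(\bar y)=s_{0,m}.
\end{equation}

Write $\lf=\mathfrak{sl}_n\oplus\mathfrak z$. For $\mathfrak a=\g,\mathfrak{sl}_n,\mathfrak z$, let $\Sigma_{\mathfrak a}$ be the quadratic Casimir vector in the currents $E$, formed with the trace form. The corresponding shifted levels are $\nu$, $\nu-1$ and $k\neq0$. So, as in the coset construction,
$$\Sigma=(\nu-1)\Sigma_\g-\nu\,\Sigma_{\mathfrak{sl}_n}-\frac{\nu(\nu-1)}{k}\,\Sigma_{\mathfrak z}$$
commutes with the $E_{ij}$, and hence with $\mu$. Under (\ref{subst}) we have $E_{i0}=0$ and $K={\rm diag}(\nu x_ip_i)$. Therefore $\sigma(\Theta\Sigma)$ equals $-\nu^2s_{2,2}$ plus a multiple of $s_{1,1}^2$. So $s_{2,2}$ is a symbol.

Now we apply Lemma \ref{circ}, noting that $s_{a,b}\circ s_{a',b'}=ab'\,s_{a+a'-1,b+b'-1}$. A product with $s_{2,2}$ on the appropriate side leads from $s_{a,b}$ to $s_{a+1,b+1}$ whenever $a+b>0$. Moreover $s_{1,m+1}\circ s_{0,b}=b\,s_{0,b+m}$. In this way we reach all the power sums.
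\end{proof}

\section{The rank one algebra $\WW_{m,1}$ and zero modes}

So far the elements of $\WW_\Gamma$ could have poles along the reflecting hyperplanes, and negative conformal weights. We now exclude negative weights, and poles in the leading terms. We begin with $n=1$, where $y=x^m$.

\begin{theorem}\label{residue}
For $n=1$ we have $o(\bar y)=x^{1-m}\,\partial_x^m\,x^{m-1}$.
\end{theorem}

\begin{proof}
We compute in $\mathcal B$, with $K=K_{11}$. By (\ref{KZ}) and (\ref{defX}),
$$\bar X_{10}=\Res_zz^{-m}\Bigl(\sum_{j\geq0}\beta_{(-j-1)}z^j\Bigr)\exp\Bigl(-m\sum_{j\geq1}K_{(-j)}\frac{z^j}{j}\Bigr)X^{-1}.$$
In the action of the zero mode on functions, $\beta_{(-j-1)}$ is replaced by $(-1)^j\beta_{(0)}$ and $K_{(-j)}$ by $(-1)^{j-1}K_{(0)}$, both placed to the right of $X^{-1}$. Hence $o(\bar X_{10})X^t=0$ and
$$o(\bar X_{10})\,\gamma X^t=\Res_z\frac{(1+z)^{-mt-1}}{z^m}\;X^{t-1}=(-1)^{m-1}\binom{mt+m-1}{m-1}X^{t-1}.$$
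We have $o(\bar X_{11})=[o(\bar X_{10}),E_{01(0)}]$ and $E_{01(0)}X^t=t\gamma X^t$. Applying $\Theta$, we obtain
$$o(\bar y)x^{mt}=m!\,t\binom{mt+m-1}{m-1}x^{mt-m}=m!\binom{mt+m-1}{m}x^{mt-m}$$
for all $t\geq0$. A differential operator is determined by these values.
\end{proof}

The following argument imitates the proof that an integrable $\mathfrak{sl}_2$-module has symmetric weights. It is suggested by the correspondence between $N=2$ and $\widehat{\mathfrak{sl}}_2$ modules in \cite{FST}.

\begin{lemma}\label{colevel}
The colevel is nonnegative on $\WW_{m,1}$.
\end{lemma}

\begin{proof}
Let $l$ be the degree for which $y,\theta$ have degree $1$ and $q,\eta$ have degree $-1$. It is preserved by $G^\pm$, and we fix it. If $v$ has fermion number $r$, then its charge is $ml-r$. Its fermionic factors contribute at least $r(r+1)/2$ to the level, so $N(v):=|v|-r(r+1)/2\geq0$. We have
$$|v|^*=N(v)+ml+r(r-1)/2 .$$
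So it suffices to show that for $l<0$ the least value $N$ of $N(v)$ on the degree $l$ part of $\WW_{m,1}$ satisfies $N\geq-ml$.

Let $N(v)=N$. A monomial of $v\in M$ has at most $N$ factors $\partial^jq$, so $r\leq N+l$. If $r<0$, a monomial of $v\in\F$ has at least $-r$ distinct factors $\partial^j\chi$, so $N\geq-r$. Thus among the fermion numbers of such vectors there is a smallest one $r_0$ and a largest one $r_1$.

On vectors of fermion number $r$, the mode $G^-_{(j)}$ changes $N(v)$ by $-j-r$, and $G^+_{(j)}$ changes it by $r-j$. The $N=2$ relations give
$$\{G^-_{(j)},G^+_{(1-j)}\}v=\Bigl(-|v|+(j-1)(ml-r)+\binom j2(2m-1)\Bigr)v.$$
If $r=r_1$, both modes annihilate $v$ for $j=-r_1$. If $r=r_0$, both annihilate $v$ for $j=1-r_0$. This gives
$$N=m(r_1+1)(r_1-l)=m\,r_0(r_0-1-l).$$
So $r_1+1$ and $r_0$ are the two distinct roots of $mt(t-1-l)=N$. Hence $r_0+r_1=l$ and $N=-m\,r_0(r_1+1)$.

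As $l<0$, we have $r_0<0$, and so $N\geq-r_0>0$. Therefore $r_1\geq0$, and $-r_0=r_1-l\geq-l$. It follows that $N\geq-ml$.
\end{proof}

\begin{proposition}\label{nopoles}
Let $\Gamma$ be any complex reflection group and $v\in\WW_\Gamma$. Then:
\begin{itemize}
\item[(i)] the coefficients of $\lt(v)$ are polynomials on $\h$;
\item[(ii)] $\delta\,o(v)\,\delta^{-1}\in D(\h)$.
\end{itemize}
\end{proposition}

\begin{proof}
Assume first that $n=1$. The modes $\bar y_{(j)}$, $j\geq0$, lower the colevel. So $\bar y_{(0)}$ is locally nilpotent by Lemma \ref{colevel}. The derivation $\xi_{\bar y,0}$ has polynomial coefficients and sends $x$ to $mp^{m-1}$. It therefore raises the order of any pole at $x=0$ by exactly one. If $\lt(v)$ had a pole, no power of $\bar y_{(0)}$ would annihilate $v$. This proves (i).

Similarly, $[o(\bar y),o(v)]=\sum_j\binom{m-1}{j}o(\bar y_{(j)}v)$ shows that $\operatorname{ad}o(\bar y)$ is nilpotent on $o(v)$. By Theorem \ref{residue}, $\operatorname{ad}\partial_x^m$ is nilpotent on $x^{m-1}o(v)x^{1-m}$, and hence on its polar part. But if an operator has principal symbol $f(x)p^b$, where $f$ has a pole, then its $l$-th commutator with $\partial_x^m$ has principal symbol $m^lf^{(l)}p^{b+l(m-1)}\neq0$. This proves (ii).

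In general, fix a hyperplane $H$ with pointwise stabilizer $\Gamma_H$, and put $D=\prod_{H'\neq H}\alpha_{H'}^{m_{H'}}$. The open set $D\neq0$ of $\h/\Gamma_H$ is \'etale over $Y$. By (\ref{ore}), and since $D_{(-1)}$ commutes with the $Q_i$, the vector $v'=D_{(-1)}^lv$ lies in $\WW_{\Gamma_H}$ for large $l$. This algebra is a tensor product of algebras of rank one, so both statements hold for it. We have $\lt(v')=D^l\lt(v)$ and $o(v')=D^lo(v)$. Hence neither $\lt(v)$ nor $\delta\,o(v)\delta^{-1}$ has a pole along $H$.
\end{proof}

\begin{corollary}\label{cft}
The algebra $\WW_\Gamma$ is of CFT type, with finite-dimensional weight spaces, and $L(1)$ vanishes in weight one. The map $\sigma$ takes values in $\C[x,p]^\Gamma$ and embeds the antichiral ring in $\C[p]^\Gamma$.
\end{corollary}

\begin{proof}
Leading terms are polynomials in $x_i,p_i$, of weight $\frac12$, in $\phi_i,\chi_i$, of weight $1$, and in their derivatives. Only the $p_i$ have colevel zero. This gives everything except the statement on $L(1)$. The vectors of weights $0$ and $\frac12$ are even, so the odd operators $G^\pm_{(1)}$ vanish in weight $\frac12$. Hence $L(1)=-\{G^-_{(1)},G^+_{(1)}\}$ vanishes in weight one.
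\end{proof}

Let us call $\Gamma$ \emph{good} if $\sigma(\WW_\Gamma)=\C[x,p]^\Gamma$. A product is good if and only if its factors are. By Theorem \ref{onto}, the groups $G(m,1,n)$ are good for all $m,n\geq1$.

For good $\Gamma$, the operators $\delta\,o(v)\delta^{-1}\in D(\h)^\Gamma$ realize all invariant principal symbols. So they exhaust $D(\h)^\Gamma$, and Theorem \ref{main3} follows.

\section{Simplicity and strong finite generation}

In this section $\Gamma$ is good and $\WW=\WW_\Gamma$. Let $\pi_1,\dots,\pi_n\in\WW$ be lifts, of level one and fermion number zero, of generically independent invariant vector fields. Then
\begin{equation}\label{stdframe}
y_i,\qquad\theta_i=G^-_{(0)}y_i,\qquad G^+_{(0)}\pi_i,\qquad\pi_i
\end{equation}
is a frame in $\WW$.

By Corollary \ref{cft} and \cite[Theorem 3.1]{Li1}, $\WW$ has an invariant bilinear form with $({\bf1},{\bf1})=1$; see \cite[Section 2.1]{BG} for superalgebras with half-integral weights. If $a$ has conformal weight $h$, then the adjoint of $a_{(j)}$ is, up to a phase,
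\begin{equation}\label{adjoint}
\sum_{t\geq0}\frac1{t!}\,(L(1)^ta)_{(2h-2-j-t)}.
\end{equation}

\begin{theorem}\label{simple}
The algebra $\WW$ is simple. It is generated by the antichiral ring, the vectors $G^\pm$, and any frame contained in $\WW$.
\end{theorem}

\begin{proof}
Let $V$ be the subalgebra so generated, and let $N\subset\WW$ be a nonzero $V$-submodule. It is graded by level and charge. By Lemma \ref{frame}, its vectors of least level have level zero. So $N$ contains a nonzero homogeneous $f\in\C[Y]$, say of degree $d$.

Let $\bar f$ be the polynomial with conjugate coefficients, and $a$ the antichiral vector with symbol $\bar f(p)$. By Proposition \ref{nopoles}, $\delta\,o(a)\delta^{-1}$ is a polynomial differential operator of order $d$ and degree $-d$. So it equals $\bar f(\partial_x)$. Now $o(a)f=\delta^{-1}\bar f(\partial_x)(\delta f)$ is an element of $\C[Y]$ of degree zero, that is, a constant $C$. We have
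$$C\cdot\bar\delta(\partial_x)\delta=\overline{\delta f}(\partial_x)(\delta f)>0 .$$
Hence ${\bf1}\in N$. In particular $\WW$ is simple, and the invariant form is nondegenerate. The orthogonal complement of $V$ is a $V$-submodule not containing ${\bf1}$. So it is zero, and $V=\WW$.
\end{proof}

The next statement will be proved in the appendix.

\begin{proposition}\label{noether}
Fix a frame and $j_0\geq1$. Let $\mathcal S\subset\F$ be the space of vectors annihilated by $a_{(j)}$ for all $a$ in the frame and all $j\geq j_0$. Then every family of finite sums of modes of $\F$ has a finite subfamily with the same joint kernel on $\mathcal S$.
\end{proposition}

\begin{theorem}\label{fg}
The algebra $\WW$ is strongly finitely generated.
\end{theorem}

\begin{proof}
By (\ref{adjoint}), a vector $v\in C_2(\WW)^\perp$ satisfies $a_{(j)}v=0$ whenever $a$ has weight $h$ and $j\geq2h$. So $C_2(\WW)^\perp\subset\mathcal S$ for the frame (\ref{stdframe}) and a suitable $j_0$.

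Apply Proposition \ref{noether} to the adjoints of the operators $a_{(-1)}$, where $a\in\WW$ is homogeneous of positive weight. We obtain $a^1,\dots,a^r$ such that a vector orthogonal to $C_2(\WW)+\sum a^i_{(-1)}\WW$ is orthogonal to all vectors of positive weight. So the classes of the $a^i$ generate the augmentation ideal of the graded algebra $R_\WW$, and hence the algebra itself. By \cite{Li2}, homogeneous vectors whose classes generate $R_\WW$ are strong generators of $\WW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The degrees of $G(m,1,n)$ are $m,2m,\dots,nm$. After Corollary \ref{cft} and Theorems \ref{onto}, \ref{simple} and \ref{fg}, it remains to find a frame in the subalgebra generated by $G^\pm$ and the two rings. Take the Poisson bracket of $s_{0,m}$ with $s_{m,0}$, repeated $m-2$ times, and then with $s_{(t+1)m,0}$. The result is a nonzero multiple of $s_{(m-1)^2+tm,\,1}$. For $0\leq t<n$ these are generically independent vector fields, and (\ref{stdframe}) applies.
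\end{proof}

\section{The $C_2$-algebra of $\WW_{m,n}$}\label{c2}

The stabilizer of a point of $\h$ in $G(m,1,n)$ is conjugate to a product of groups $G(m,1,n_0)$ and $G(1,1,n_i)$, so it is good. By the Nullstellensatz, the isomorphism in Theorem \ref{main2} is therefore a consequence of the following result. Quasi-lisseness follows, since a finite symplectic quotient has finitely many symplectic leaves.

\begin{theorem}\label{points}
Assume that the stabilizers in $\Gamma$ of all points of $\h$, including the origin, are good. Then every algebra homomorphism $\epsilon:R_{\WW_\Gamma}\to\C$ has the form $a\mapsto\sigma(a)(x,p)$ for some $(x,p)\in\h\oplus\h^*$.
\end{theorem}

We argue by induction on the order of $\Gamma$. The statement is clear for the trivial group and is compatible with products, so we may assume that $\h^\Gamma=0$. Write $\WW=\WW_\Gamma$ and $R=R_\WW$. Let $\X$ be the variety of $R$, and let $\X_1\cong(\h\oplus\h^*)/\Gamma$ be the closed subvariety defined by $\ker\sigma$. Level and colevel define an action of $(\C^\times)^2$ on both.

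\begin{lemma}\label{local}
If $\epsilon(y_i)\neq0$ for some $i$, then $\epsilon\in\X_1$.
\end{lemma}

\begin{proof}
Choose $x^0\in\h$ with $y_i(x^0)=\epsilon(y_i)$ for all $i$. Its stabilizer $\Gamma'$ is a proper reflection subgroup. Let $D=\prod_{H\not\ni x^0}\alpha_H^{m_H}$ and $U=\{D\neq0\}\subset\h/\Gamma'$. Then $U$ is \'etale over $Y$, and $\WW(U):=\Omega(U)\cap\F$ contains both $\WW$ and $\WW_{\Gamma'}$.

Write $f\cdot v$ for multiplication of the coefficients of $v$ by $f$ in the coordinates $y_i$. We have $y_i\cdot v=y_{i(-1)}v$ and $\Omega(U)=\OO(U)\otimes_{\C[Y]}M$. This multiplication commutes with the $Q_j$. The operators $\sum_j(\partial y_i/\partial x_j)\cdot Q_j$ commute with $\Gamma$, so they define a $\C[Y]$-linear map $M\to\Omega(\h^\circ/\Gamma)^{\oplus n}$. Its kernel is $\WW$, and the kernel of its base change to $U$ is $\WW(U)$. By flatness,
$$\WW(U)=\OO(U)\otimes_{\C[Y]}\WW .$$

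Extend $\epsilon$ to $\WW(U)$ by $\epsilon(f\cdot a)=f(x^0)\epsilon(a)$. For $a,b\in\WW$, Wick's theorem gives a finite expansion
$$(f\cdot a)_{(j)}(f'\cdot b)=\sum_{\alpha,\alpha'}(\partial_y^\alpha f\;\partial_y^{\alpha'}f')\cdot c_{\alpha\alpha'},$$
with $c_{\alpha\alpha'}$ independent of $f$ and $f'$. Taking monomials in $y$ for $f$ and $f'$, we see inductively that $c_{\alpha\alpha'}\in\WW$. So the value of $\epsilon$ on this product depends only on finite jets of $f,f'$ at $x^0$, and we may replace $f,f'$ by polynomials in $y$. Hence the identities $\epsilon(u_{(-2)}v)=0$ and $\epsilon(u_{(-1)}v)=\epsilon(u)\epsilon(v)$ hold on $\WW(U)$.

By induction, the restriction of $\epsilon$ to $\WW_{\Gamma'}$ is evaluation of the symbol at a point $(x,p)$. Here $x\in\Gamma'x^0=\{x^0\}$. For $a\in\WW$ and large $l$ we have $D_{(-1)}^la\in\WW_{\Gamma'}$, and so $D(x^0)^l\epsilon(a)=D(x^0)^l\sigma(a)(x^0,p)$.
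\end{proof}

Let $Z$ be the closure of $\X\setminus\X_1$. It is a union of irreducible components of $\X$, and all $y_i$ vanish on it by Lemma \ref{local}.

\begin{lemma}\label{meet}
We have $Z\cap\X_1\subset\{0\}$.
\end{lemma}

\begin{proof}
Minimal primes are stable under derivations, so $Z\cap\X_1$ is a Poisson subvariety of $\X_1$. It lies in $\{x=0\}$. If it contained $(0,p)$ with $p\neq0$, choose a homogeneous $f\in\C[p]^\Gamma$ of positive degree with $f(p)\neq0$. Then $df(p)\neq0$, and the Hamiltonian trajectory $(t\,df(p),p)$ leaves $\{x=0\}$.
\end{proof}

It remains to exclude components which meet $\X_1$ only at the origin. We view a point of $\X$ as a functional on $\WW$ for which all fields are bounded at $z=\infty$, and we vary the order of growth. The procedure is modelled on the Newton polygon of an irregular connection.

Choose strong generators $a^1,\dots,a^r$ of positive weight, homogeneous for all gradings, with $a^1=y_1$. For $\lambda=(\lambda_1,\lambda_2)\in\mathbb R^2$ and homogeneous $a$, put $\lambda(a)=\lambda_1|a|+\lambda_2|a|^*$. Call $-j-1-\lambda(a)$ the \emph{excess} of $a_{(j)}$. Let $N_\lambda$ be the space of functionals $\varphi$, in the full dual of $\WW$, such that $\varphi\circ a_{(j)}=0$ for all modes of positive excess.

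\begin{lemma}\label{excess}
Assume that $\lambda_1+\lambda_2>-1$.
\begin{itemize}
\item[(i)] It suffices to check the definition of $N_\lambda$ on the modes of $a^1,\dots,a^r$.
\item[(ii)] The space $N_\lambda$ is an $R$-module. Here $a$ acts by composition with its mode of excess zero, and by zero if $\lambda(a)\notin\Z$.
\end{itemize}
\end{lemma}

\begin{proof}
In the commutator formula
$$[a_{(i)},b_{(j)}]=\sum_{t\geq0}\binom it(a_{(t)}b)_{(i+j-t)},$$
the excess of the $t$-th term is the sum of the excesses of $a_{(i)}$ and $b_{(j)}$, plus $(t+1)(1+\lambda_1+\lambda_2)>0$. In the formula $(\partial a)_{(j)}=-ja_{(j-1)}$, the mode on the right has the larger excess. A mode of $a_{(-1)}b$ is a sum of products of a mode of $a$ and a mode of $b$, whose excesses add up to its own.

We prove (i) by induction on the conformal weight. Consider such a product in which one factor has positive excess and the total excess is nonnegative. Move that factor to the left, where it annihilates $\varphi$. The commutator involves modes of positive excess of vectors of smaller weight, so it annihilates $\varphi$ as well. This gives (i).

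The same computation shows that in the mode of excess zero of $a_{(-1)}b$, only the product of two modes of excess zero survives. By the first two formulas, modes of excess zero preserve $N_\lambda$ and supercommute on it, and those of derivatives act by zero. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
The operator $y_{1(-1)}$ is injective on $\WW\subset M$. Since $L(1)y_1=0$ and the invariant form is nondegenerate, (\ref{adjoint}) shows that $y_{1(d_1-1)}$ is surjective. Its excess is $-d_1(1+\lambda_2)$. Thus
\begin{equation}\label{barrier}
\text{for }\lambda_2<-1,\text{ no }\varphi\neq0\text{ satisfies the conditions of }N_\lambda\text{ for }a^1.
\end{equation}

Call $\lambda$ \emph{admissible} if $\lambda_1\geq0$, $\lambda_1+\lambda_2>-1$, and the support of the $R$-module $N_\lambda$ is not contained in $\X_1$. Suppose that $\X\neq\X_1$. A point of $\X\setminus\X_1$ is an element of $N_{(0,0)}$, so $(0,0)$ is admissible. From any admissible $\lambda$ we now construct another one.

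Choose $\varphi\in N_\lambda$ whose annihilator $\mathfrak p$ is prime, with zero set not contained in $\X_1$. This is possible because $R$ is Noetherian and its odd elements generate a nilpotent ideal. The zero set of $\mathfrak p$ lies in $Z$. Let $A=\{i:a^i\notin\mathfrak p\}$, a nonempty set, and choose a zero $z$ of $\mathfrak p$ with $a^i(z)\neq0$ for all $i\in A$.

For $i\in A$ we have $|a^i|>0$, because the $y_j$ vanish on $Z$. We also have $|a^i|^*>0$. Otherwise the limit of $z$ under the colevel action would be a nonzero point of $Z$ on which all vectors of positive colevel vanish. Such a point is a character of the antichiral ring $\C[p]^\Gamma$, so it lies in $\X_1$, contrary to Lemma \ref{meet}. Put
$$\tau=\min_{i\in A}\frac{|a^i|}{|a^i|^*}>0,\qquad w_i=|a^i|-\tau|a^i|^*,\qquad A_0=\{i\in A:w_i=0\}.$$

Let $e_i\in\Z\cup\{-\infty\}$ be the largest value of $-j-1$ with $\varphi\circ a^i_{(j)}\neq0$. Then $e_i=\lambda(a^i)$ for $i\in A$, and $e_i<\lambda(a^i)$ for the other $i$. So the inequalities
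$$e_i\leq\lambda(a^i)+sw_i\qquad(1\leq i\leq r)$$
hold for small $s>0$. By (\ref{barrier}) there is a largest $s$ for which they hold, and $\lambda'=\lambda+s(1,-\tau)$ satisfies $\lambda_2'\geq-1$. Also $\lambda'_1>0$. By Lemma \ref{excess}, $\varphi\in N_{\lambda'}$.

We claim that $\lambda'$ is admissible. Let $z'$ be the point with coordinates $a^i(z)$ for $i\in A_0$, and zero for the other $i$. It is the limit of $z$ under a one-parameter subgroup with weights proportional to the $w_i$. So $z'\in Z\setminus\{0\}$, and $z'\notin\X_1$ by Lemma \ref{meet}. Choose a bihomogeneous polynomial $F$ in the even generators which vanishes on $\X_1$ but not at $z'$. Let $F_0$ be the sum of its monomials involving only the $a^i$ with $i\in A_0$. Then $F_0(z)=F(z')\neq0$, so $F_0\notin\mathfrak p$.

In every monomial of $F$ the $w_i$ add up to zero. So each monomial of $F-F_0$ contains a generator with $w_i>0$, or one with $w_i=0$ and $i\notin A$. In both cases $e_i<\lambda'(a^i)$, and this generator annihilates $\varphi$ in the module $N_{\lambda'}$. On the other hand, the $a^i$ with $i\in A_0$ act through the same modes in $N_\lambda$ and $N_{\lambda'}$. Hence in $N_{\lambda'}$ we have $F^l\varphi=F_0^l\varphi\neq0$ for all $l$. This proves the claim.

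The value $\lambda'(a^i)$ is an integer for $i\in A_0$. By the maximality of $s$, it is also an integer for some $i$ with $w_i<0$. These two generators have nonproportional bidegrees. So $\lambda'$ belongs to a finite union of lattices in $\mathbb R^2$, which depends only on the generators.

Starting from $(0,0)$ and iterating, we obtain infinitely many distinct points of this discrete set. They satisfy $-1\leq\lambda_2\leq0$ and $0\leq\lambda_1\leq1/\tau_0$, where $\tau_0$ is the least positive ratio $|a^i|/|a^i|^*$. This is impossible, and so $\X=\X_1$.
\end{proof}

\section{Appendix: A finiteness lemma}

Here we prove Proposition \ref{noether}. The idea is that a vector of $\mathcal S$ is determined by its dependence on finitely many variables, where differential operators form a Noetherian ring.

We regard $\F$ as a supercommutative algebra graded by depth. Call a variable \emph{high} if its depth is at least $j_0-\frac12$. Let $\mathcal P\subset\F$ be the $\OO(\h^\circ)$-subalgebra generated by the finitely many other variables, and let ${\rm pr}:\F\to\mathcal P$ set the high variables to zero.

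Let $\mathcal E$ be the ring of series $\sum_{i\geq i_0}D_i$, $i\in\frac12\Z$, where $D_i:\F\to\F$ raises depth by $i$ and is a differential operator of finite order for the $\mathcal P$-module structure. These series act on the completion of $\F$ with respect to depth. By (\ref{wick}), all modes of $\F$ belong to $\mathcal E$.

Let $\mathbf N=\sum_{w\ {\rm high}}w\,\partial/\partial w$. By Lemma \ref{frame}(i) we can write
$$\mathbf N=\sum_a\sum_{j\geq j_0}c_{a,j}\,\xi_{a,j},$$
where $a$ runs over the frame and $c_{a,j}\in\F$ has depth $j-\dep\lt(a)$. Define $B$ by
$$\sum_a\sum_{j\geq j_0}c_{a,j}\,a_{(j)}=\mathbf N+B .$$
By (\ref{wick}), $B$ has components only in positive degrees. Its component of degree $i$ is a locally finite sum of differential operators of order at most $i+1$. Hence $B\in\mathcal E$.

Let $\mathbf N'$ be zero on $\mathcal P$ and inverse to $\mathbf N$ on $\ker{\rm pr}$. It is $\mathcal P$-linear of degree zero, so it lies in $\mathcal E$. For $v\in\mathcal S$ we have $\mathbf Nv=-Bv$, and therefore ${\rm pr}\,v=v-\mathbf N'\mathbf Nv=(1+\mathbf N'B)v$. Thus
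$$v=(1+\mathbf N'B)^{-1}\,{\rm pr}\,v\qquad(v\in\mathcal S),$$
where the inverse is a geometric series in $\mathcal E$.

Let $D(\mathcal P)$ be the ring of differential operators on $\mathcal P$. It is the tensor product of the differential operators on a smooth affine variety with a finite-dimensional Clifford algebra, so it is left Noetherian. Let $\widehat D(\mathcal P)$ be the ring of series $\sum_{i\geq i_0}D_i$ with $D_i\in D(\mathcal P)$ of degree $i$. This ring is also left Noetherian. Indeed, given a left ideal, choose finitely many elements whose lowest terms generate all its lowest terms. By successive approximation these elements generate the ideal.

Let $D\in\mathcal E$, and let $u$ be a monomial in the high variables. Restrict $D(1+\mathbf N'B)^{-1}$ to $\mathcal P$ and take the coefficient of $u$. This defines an element $D^u\in\widehat D(\mathcal P)$. For $v\in\mathcal S$, we have $Dv=0$ if and only if $D^u\,{\rm pr}\,v=0$ for all $u$.

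Now let $D$ run over the given family. The left ideal generated by all the $D^u$ is generated by finitely many of them. The corresponding operators $D$ form the required subfamily. \qed

\end{document}
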